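# Tight I/O Lower Bounds for Tensor Programs

Claude

*Autonomous unpublished manuscript*

## Abstract

The attainable combinations of arithmetic, storage and I/O are determined for fixed programs made of tensor contractions, convolutions and elementwise functions, on a machine with any fixed number of memory levels. Earlier tight bounds treat one loop nest or one particular program, and usually prescribe which intermediate quantities are formed. Here an algorithm is any straight-line program that is correct over every commutative semiring, so contractions may be reordered, statements fused and values recomputed. Every such algorithm is shown to be matched, in all resources at once and up to a polylogarithmic factor, by a recursively blocked algorithm whose block sizes solve one of finitely many linear programs. For I/O between a fast memory and an unbounded slow memory, the factor is a constant. The proof works by (1) tracing each term of the result through the algorithm, and (2) converting the entropy of a random term, conditioned on when it is processed, into nested tiles. Three applications are discussed.

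## 1 Introduction

Moving data often costs more than computing with it, so it matters how little movement a computation requires. For ordinary matrix multiplication the answer is known precisely. Smith, Lowery, Langou and van de Geijn [1] showed that the leading term is $2mnk/\sqrt M$ with a fast memory of capacity $M$, and proposed carrying their reasoning to other operations.

Most applications consist of several operations, and lower bounds for the parts do not combine. An intermediate array can be consumed before it leaves fast memory, or recomputed instead of stored. Distributivity can replace it with a different array altogether. A choice that saves I/O at one level of memory can raise the arithmetic, or the I/O at another level. Compilers search through such choices, but to our knowledge no general theorem says whether something better lies outside the space they search.

This paper gives such a theorem for programs with a fixed number of statements and arbitrary dimensions. It has two parts.

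1. **Every algorithm yields a plan.** A plan is a constant-size description of a nest of tiled and fused loops. From any algorithm we extract a plan that is no worse in arithmetic, in storage at each level, and in I/O at each level, up to a polylogarithmic factor (Theorem 3.8). If only the I/O between two levels is counted, a constant factor suffices (Theorem 3.10).
2. **Every plan yields an algorithm**, with only constant-factor loss (Theorems 4.3 and 4.4).

Thus tiling, fusion, recomputation and the choice of contraction order already achieve the whole tradeoff between these resources. We use this to remove an assumption from a known bound for a tensor decomposition kernel, and to determine an arithmetic–I/O tradeoff and a time–space tradeoff.

As in [1], algorithms that rely on cancellation, such as Strassen's, are excluded. Unlike [1], we do not determine leading constants.

## 2 Problem Definition and Model of Computation

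### 2.1 Problem Definition

**Definition 2.1 (Tensor program).** A tensor program consists of input tensors and a list of statements, the last of which defines the output. A statement defines a new tensor by
$$T[i]=f_T\big(S_1(i),\dots,S_k(i)\big),$$
where each argument is a *sum* of the form
$$S(i)=\sum_r\ \prod_q T_q[\phi_q(i,r)].$$
Here $i$ and $r$ are possibly empty tuples of indices, and an index $v$ ranges over $\{1,\dots,n_v\}$. Each sum has at least one *factor* $T_q$, which is an input or is defined earlier. The *subscripts*, meaning the components of $\phi_q$, are integer affine functions that stay within the range of $T_q$. Each statement has its own function $f_T$, about which nothing is assumed. We require the following.

- **(P1)** The factors of one sum are different tensors.
- **(P2)** Each summation index is, by itself, a subscript of some factor of its sum.
- **(P3)** For fixed summation indices, the subscripts on the right-hand side determine $i$.

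A network of contractions is a single sum, so its contraction order is left to the algorithm. The definition also covers convolution layers $f(\sum_r A[i+r]B[r])$, a fixed number of stencil sweeps, and attention. A repeated factor can be passed through an identity statement. The bounds then apply to algorithms that do not exploit the repetition.

We *unfold* the program. Starting at the output, replace each occurrence of a defined tensor by a private copy of its statement, with fresh summation indices. This gives a tree of statements, with the output statement at the top. Let $V$ be the set of output indices and summation indices. Every subscript is now an affine function on
$$\Omega=\prod_{v\in V}\{1,\dots,n_v\},\qquad N=|\Omega|.$$
Unfolding is only notation. Algorithms may share whatever they like.

### 2.2 Model of Computation

The machine has memory levels $0,\dots,L$. Level $j$ has $M_j$ cells, where $M_0\le\dots\le M_L\le\infty$. Inputs are read-only, the output is write-only, and neither counts toward these capacities. There are four types of instructions.

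1. **Read.** Place an input entry in a cell.
2. **Copy.** Place the contents of one cell in another.
3. **Add or multiply.** Combine the contents of two cells and place the result in a cell.
4. **Apply.** Evaluate some $f_T$ on the contents of cells. Place the result in a cell or, for the last statement, in an output entry.

Instructions that read an input or write an output have level $L$. Any other instruction has the highest level among the cells it touches.

**Definition 2.2 (Algorithm).** An algorithm is a sequence of instructions that produces the output for every commutative semiring, every choice of the functions $f_T$, and all inputs. Its cost $Q_j$ is the number of its instructions of level at least $j$.

So $Q_0$ is the total work. If $L=1$ and $M_1=\infty$, then $Q_1$ is the usual I/O cost up to a constant factor, since an instruction on slow cells can be simulated with $O(1)$ transfers and $O(1)$ fast cells. The case $L=0$ concerns time and space alone.

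We run algorithms on *formal values*. These are polynomials with nonnegative integer coefficients in *atoms*. An atom is an input entry or a formal expression $f_T(p_1,\dots,p_k)$ with formal values as arguments. Formal values form a commutative semiring, so every algorithm is correct on them. No monomial ever cancels, and no computed value has a constant term.

Different tensor entries are different atoms, by induction over the statements. Indeed, a monomial of a sum reveals the subscripts of its factors by (P1), and hence its summation indices by (P2). If $T[i]$ and $T[i']$ are the same atom, their sums are equal, and (P3) gives $i=i'$.

Throughout, $C$ and the constants in $O(\cdot)$ depend only on $L$ and the form of the program, including the coefficients of indices in its subscripts. They do not depend on ranges or capacities. Logarithms and entropies are in base 2.

## 3 Finding the I/O Lower Bound

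We first show that, whatever the algorithm, each point of $\Omega$ travels along one of boundedly many trees. We then describe tiles, and obtain them from the times at which the nodes of these trees are executed.

**Definition 3.1 (Tree).** A tree has an *apply node* for each statement of the unfolded program and a *read node* for each occurrence of an input. Together these are the *entry nodes*. The root is the apply node of the output.

For each sum, the entry nodes of its factors are the leaves of a binary tree of *multiply nodes*, whose top is joined to the apply node of its statement. Each edge may then be subdivided by at most $2L$ *pass nodes*.

Each resulting edge has a level in $\{0,\dots,L\}$. Read nodes and the root have level $L$. Any other node has the highest level among its edges.

Let $\mathcal V$ be the space of rational linear forms in the indices. For a subspace $U\subseteq\mathcal V$, write $x_U$ for the values at $x$ of the forms in $U$.

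The *bag* $\beta(a)$ of an entry node is the span of the linear parts of the subscripts of its entry. For an edge $e$, let $\mathrm{Low}(e)$ be the sum of the bags of the entry nodes below $e$, and $\mathrm{Up}(e)$ the sum of the bags of the other entry nodes. The *label* of $e$ is
$$\partial e=\mathrm{Low}(e)\cap\mathrm{Up}(e).$$
The bag of a multiply or pass node is the sum of the labels of its lower edges.

For an apply node $p$, let $W_p$ be the set of summation indices of its statement and of all statements below it.

**Lemma 3.2.**

- (a) The bag of a node lies in $\mathrm{Low}(e)$ if the node is below $e$, and in $\mathrm{Up}(e)$ otherwise.
- (b) The bag of a node contains the labels of all its edges.
- (c) Every bag below an apply node $p$ lies in $\beta(p)+\operatorname{span}W_p$. The bag $\beta(p)$ involves only output indices and summation indices of statements strictly above $p$.
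- (d) If $x,y\in\Omega$ agree on $\partial e$, some $z\in\Omega$ agrees with $x$ on $\mathrm{Low}(e)$ and with $y$ on $\mathrm{Up}(e)$. We call $z$ their *gluing* across $e$.

*Proof.* (a) For entry nodes this is the definition. Any other bag is a sum of labels $\partial e'$ of lower edges. If $e'$ is below $e$, then $\partial e'\subseteq\mathrm{Low}(e)$. If $e'$ equals $e$ or is above it, then $\partial e'\subseteq\mathrm{Up}(e')\subseteq\mathrm{Up}(e)$. Otherwise $\partial e'\subseteq\mathrm{Low}(e')\subseteq\mathrm{Up}(e)$.

(b) The two labels at a pass node coincide. At a multiply node with upper edge $e_0$ and lower edges $e_1,e_2$, write a form in $\partial e_0$ as $u_1+u_2$ with $u_q\in\mathrm{Low}(e_q)$. Then $u_1\in\mathrm{Up}(e_0)+\mathrm{Low}(e_2)=\mathrm{Up}(e_1)$, so $u_1\in\partial e_1$. Likewise $u_2\in\partial e_2$.

For an edge $e$ at an entry node $p$, consider the sums of $p$'s statement that lie below $e$, if any, and all sums below those. The space $\mathrm{Low}(e)$ lies in $\beta(p)$ plus the span of their summation indices. These indices occur in neither $\beta(p)$ nor $\mathrm{Up}(e)$, so $\partial e\subseteq\beta(p)$.

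(c) This follows from the substitutions made in unfolding, together with (a).

(d) A rational point $z$ exists by linear algebra. Every index is a subscript of an entry node, by (P2) or because it is an output index. It therefore lies in $\mathrm{Low}(e)$ or $\mathrm{Up}(e)$, so $z_v\in\{x_v,y_v\}$. ∎

**Lemma 3.3.** Given an algorithm, one can assign to each $x\in\Omega$ a tree, an instruction $g_a(x)$ for each node $a$, and a *chain* of values for each edge, with the following properties.

- **(T1)** The chain of an edge $e$ from $c$ up to $a$ starts with the result of $g_c$ and ends with an operand of $g_a$. Each value is passed to the next by an addition or a copy, and is held until then in a cell whose level is at most that of $e$. The level of $g_a$ is at least that of $a$.
- **(T2)** Once the tree is fixed, any value in the chain of $e$ determines $x_{\partial e}$, and $g_a(x)$ determines $x_{\beta(a)}$.
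- **(T3)** For an apply node $p$, the instruction $g_p(x)$ depends only on the output indices and the summation indices of statements strictly above $p$.

*Proof.* For each instruction and each monomial of its result, fix one way in which the monomial arises. For an addition or copy, this is an operand that contains it. For a multiplication, it is a factorization into monomials of the two operands.

Assign to the root the instruction that writes the output entry at $x$. Suppose $g_p$ has been assigned and produces the atom of $p$ at $x$. Its operands must hold the sums of $p$'s statement. Each sum contains the monomial $\prod_qT_q[\phi_q(x)]$. Follow the fixed choices down from this monomial until read or apply instructions are reached. This gives a binary tree of multiplications, joined by chains, whose leaves produce the factors. Continue from the leaves that are apply instructions. Property (T3) is immediate.

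For (T2), the atom produced at an entry node reveals its subscripts. Now take a value in the chain of an edge $e$ within a sum $S$. Let $J$ be the set of factors of $S$ below $e$, and let $m$ be any monomial of the value. Nothing cancels, so $m$ times the factors outside $J$ at $x$ is a monomial of $S$ at $x$. It is therefore the term belonging to a point $x'$ that differs from $x$ only in the summation indices of $S$.

By (P1), the factors outside $J$ have equal subscripts at $x$ and $x'$. Hence $x$ and $x'$ agree on $\mathrm{Up}(e)$. Also, $m$ reveals $x'$ on the bags of the factors in $J$, whose sum contains $\partial e$ by Lemma 3.2(b). So $m$ reveals $x_{\partial e}$. The assertion for the remaining nodes follows by looking at their operands.

It remains to insert pass nodes. Suppose the values of a chain are held at levels $\ell_0,\dots,\ell_s$. Make the instruction that leads from value $q-1$ to value $q$ a pass node if
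$$\ell_q>\max(\ell_0,\dots,\ell_{q-1})\quad\text{or}\quad \ell_{q-1}>\max(\ell_q,\dots,\ell_s).$$
At most $2L$ instructions qualify. Give each resulting edge the highest level in its piece of the chain.

Consider the instruction at the lower end of a piece. If it starts the chain or meets the first condition, the cell it writes has the highest level in the piece. If it meets the second condition, it reads a cell of still higher level. The upper end is symmetric. This proves (T1). ∎

Next we define tiles. Let $\mathcal S$ be the smallest family of subspaces that contains $0$, the span of each index and the bag of each entry node, and is closed under sums and intersections. It contains all labels and bags. For $W\subseteq V$, let $\mathcal V_{-W}$ be the span of the indices outside $W$.

**Definition 3.4 (Tile).** A tile $F$ is an increasing, right-continuous family of subspaces $F_\lambda\in\mathcal S$, $\lambda\ge0$, such that $v\in F_\lambda$ whenever $n_v\le2^\lambda$. The *size* $|U|_F$ of a subspace $U$ is given by
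$$\log|U|_F=\int_0^\infty\big(\dim U-\dim(U\cap F_\lambda)\big)\,d\lambda .$$
A tile $F'$ *refines* $F$ if $F_\lambda\subseteq F'_\lambda$ for all $\lambda$. A tile is *full on* $W$ if, for all $\lambda$,
$$F_\lambda=(F_\lambda\cap\mathcal V_{-W})+\operatorname{span}\{v\in W:n_v\le2^\lambda\}.$$

One should think of $F_\lambda$ as the forms that vary by about $2^\lambda$ or less within a block of $\Omega$. If every subscript is a single index, a tile is simply a box with sides $1\le t_v\le n_v$. Sizes are then products of sides, refinement means smaller sides, and fullness means $t_v=n_v$ for $v\in W$.

The next lemma plays the role of the Loomis–Whitney inequality in [1]. It produces tiles, and nested ones, where that inequality only bounds a volume. It is proved in Appendix A.

**Lemma 3.5.** Let $X$ be uniform on a set $E\subseteq\Omega$ with $|E|\ge N/\Lambda$. For each $W\subseteq V$, and each function $Z$ on $E$ that depends only on the indices outside $W$, there is a tile $F=F(Z,W)$, full on $W$, such that:

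- (a) $|U|_F\le\Lambda\,2^{H(X_U\mid Z)}$ for all $U\in\mathcal S$;
- (b) $N/|\mathcal V|_F\le\Lambda\,2^{H(Z)}$;
- (c) $|U|_F=1$ if $U\in\mathcal S$, $U\subseteq\mathcal V_{-W}$, and $Z$ determines $X_U$;
- (d) $F(Z',W')$ refines $F(Z,W)$ if $Z'$ determines $Z$ and $W'\subseteq W$.

A *cluster* $\gamma$ is a connected set of nodes. Let $W_\gamma$ be the union of $W_p$ over its apply nodes. These are the indices that cannot be blocked while $\gamma$ is executed as a unit, because $f_T$ needs complete sums.

A node of $\gamma$ is *open* if no apply node of $\gamma$ lies strictly above it. If $p$ is an open apply node, then neither $\beta(p)$ nor $g_p(x)$ depends on an index in $W_\gamma$, by Lemma 3.2(c) and (T3).

**Definition 3.6 (Plan).** A plan consists of a tree, a recursive splitting of it, and a tile $F^\gamma$ for each cluster $\gamma$ in the splitting. The splitting starts from the whole tree and divides each cluster in two by deleting an edge, until single nodes remain. We require that:

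1. the tiles of the two parts of $\gamma$ refine $F^\gamma$;
2. $F^\gamma$ is full on $W_\gamma$;
3. $|\beta(a)|_{F^{\{a\}}}=1$ for every node $a$.

The *footprint* of an edge $e$ is $|\partial e|_{F^\gamma}$, where $\gamma$ is the cluster split at $e$. The *count* of a node $a$ is $N/|\mathcal V|_{F^{\{a\}}}$.

**Lemma 3.7.** There is a finite family $\mathcal S_0\subseteq\mathcal S$, depending only on $L$ and the form of the program, with the following property. Any family of tiles indexed by clusters of a tree can be replaced by one that uses only subspaces in $\mathcal S_0$. The replacement preserves refinement, fullness, and the sizes of all bags, labels and $\mathcal V$.

*Proof.* The tiles use a bounded list of subspaces. Define the *type* of this list to record the tree, the tile to which each subspace belongs, and the containments among the subspaces. It also records the dimension of the intersection of each subspace with every bag, every label, and the span of every subset of $V$.

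There are finitely many types. Choose one list of each type that occurs, and let $\mathcal S_0$ consist of their members. Substitute the chosen list for the given one, keeping the values of $\lambda$ at which the tiles jump.

The properties in question depend only on the type and the jumps. In particular, fullness on $W$ says that $\dim F_\lambda-\dim(F_\lambda\cap\mathcal V_{-W})$ is the number of $v\in W$ with $n_v\le2^\lambda$. ∎

In plans, and in Definition 3.9 below, we may therefore assume that tiles use only $\mathcal S_0$.

**Theorem 3.8.** Suppose a tensor program has an algorithm with capacities $M_0,\dots,M_L$ and costs $Q_0,\dots,Q_L$. Then it has a plan in which, for every $j$,

- each edge of level $j$ has footprint at most $\Lambda M_j$, and
- each node of level $j$ has count at most $\Lambda Q_j$,

where $\Lambda=C(\log 2N)^C$.

*Proof.* Apply Lemma 3.3. Only $O(N)$ instructions occur as some $g_a(x)$. Number these $0,1,2,\dots$ in order of execution, and let $\tau_a(x)$ be the number of $g_a(x)$. The *height* of an edge from $c$ up to $a$ is the least integer $\eta\ge0$ such that
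$$\lfloor\tau_c/2^\eta\rfloor=\lfloor\tau_a/2^\eta\rfloor .$$
It lies between $1$ and $O(\log2N)$. There are boundedly many trees, each of bounded size. Hence some set $E$ of at least $N/\Lambda_0$ points shares one tree and one list of heights, where $\Lambda_0\le C(\log2N)^C$. Let $X$ be uniform on $E$.

Split each cluster $\gamma$ at an edge of greatest height, and call this height $\eta(\gamma)$. Put $\eta(\gamma)=0$ for a single node. Since $\gamma$ is connected,
$$Z_\gamma=\lfloor\tau_a/2^{\eta(\gamma)}\rfloor$$
is the same for all $a\in\gamma$.

If $\gamma$ has an apply node, choose $a$ to be an open one. This shows that $Z_\gamma$ depends only on indices outside $W_\gamma$. Otherwise $W_\gamma$ is empty. So we may put $F^\gamma=F(Z_\gamma,W_\gamma)$.

Splitting does not increase $\eta$, so the variable $Z$ of either part determines $Z_\gamma$. Lemma 3.5(d) then gives the first condition on a plan, and the second holds by construction. The third follows from (T2) and Lemma 3.5(c), since $Z_{\{a\}}=\tau_a$.

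Suppose $\gamma$ is split at an edge $e$ of level $j$ and height $\eta$, running from $c$ up to $a$. Whenever $Z_\gamma=z$,
$$\tau_c<z2^\eta+2^{\eta-1}\le\tau_a .$$
Consider the instant just before the instruction numbered $z2^\eta+2^{\eta-1}$. By (T1), some value of the chain of $e$ is then in a cell of level at most $j$. This instant depends only on $z$. By (T2), $X_{\partial e}$ therefore takes at most $M_0+\dots+M_j$ values given $z$. Lemma 3.5(a) bounds the footprint by $\Lambda_0(L+1)M_j$.

Finally, if $a$ has level $j$, then $\tau_a$ takes at most $Q_j$ values by (T1). Lemma 3.5(b) bounds its count by $\Lambda_0Q_j$. ∎

The conclusion is a finite optimization problem. When every subscript is a single index, put $y_v^\gamma=\log t_v^\gamma$. For each tree and splitting, a plan with footprints at most $M_j$ and counts at most $Q_j$ is a solution of
$$
\begin{aligned}
&0\le y_v^{\gamma'}\le y_v^\gamma\le\log n_v&&(\gamma'\text{ a part of }\gamma),\\
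&y_v^\gamma=\log n_v\quad(v\in W_\gamma),&&y_v^{\{a\}}=0\quad(v\in\beta(a)),\\
&\textstyle\sum_{v\in\partial e}y_v^\gamma\le\log M_j&&(\gamma\text{ split at }e\text{ of level }j),\\
&\textstyle\sum_{v\in V}(\log n_v-y_v^{\{a\}})\le\log Q_j&&(a\text{ of level }j).
\end{aligned}
$$
For general subscripts one also chooses subspaces from $\mathcal S_0$, and the relative order of the jumps and the numbers $\log n_v$. The conditions are then again linear. In that case Lemma 3.7 shows that the list of linear programs is finite, but does not compute it.

In the setting of [1], where arithmetic is free and there are two levels, the logarithms can be removed and plans take a simpler form.

**Definition 3.9 (Kernels).** Take a tree without pass nodes and delete some of its edges. The remaining components are *kernels*. The *ports* of a kernel are the labels of its incident deleted edges, the bags of its read nodes, and the bag of the root if it contains the root.

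Let $K(M)$ be the least $K$ for which, for some tree and deleted edges, every kernel $\gamma$ has a tile $F$, full on $W_\gamma$, with
$$|U|_F\le M\ \text{ for each port }U,\qquad N/|\mathcal V|_F\le K.$$

**Theorem 3.10.** If $L=1$ and $M_0=M$, every algorithm satisfies
$$Q_1\ \ge\ \frac{M\,K(CM)}{C}-M .$$

*Proof.* Divide the algorithm into at most $Q_1/M+1$ segments, each with at most $M$ instructions of level 1. For each $x$, take the tree of Lemma 3.3 before pass nodes are inserted. Delete each edge whose two end instructions lie in different segments. A constant fraction $E$ of $\Omega$ shares the same tree and deleted edges.

All the instructions of a kernel $\gamma$ lie in one segment $Z_\gamma$. As before, $Z_\gamma$ depends only on indices outside $W_\gamma$. We claim that $X_U$ takes $O(M)$ values given $Z_\gamma$, for every port $U$.

- The chain of a deleted lower edge contains a value made before the segment and used in it. This value is in fast memory when the segment starts, or is an operand of one of its level-1 instructions.
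- The chain of a deleted upper edge contains a value made in the segment and used after it. This value is in fast memory when the segment ends, or is the result of one of its level-1 instructions.
- A read node or the root corresponds to one of the segment's level-1 instructions.

Each case leaves $O(M)$ possibilities, so (T2) proves the claim. By Lemma 3.5, the tile $F(Z_\gamma,W_\gamma)$ has ports of size $O(M)$ and satisfies $N/|\mathcal V|_F=O(Q_1/M+1)$. ∎

## 4 Attaining the I/O Lower Bound

We show that computation can be divided into blocks, measure the blocks given by a tile, and assemble an algorithm. We then apply the results to three programs.

### 4.1 Blocked evaluation

Fix a tree. A *block* is a subset of $\Omega$ that is closed under gluing across every edge. The set $\Omega$ is a block. By Lemma 3.2(a), imposing on a block a condition that depends on only one bag gives another block.

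In a block $B$, the *instances* of a node $a$ are the distinct values $x_{\beta(a)}$ for $x\in B$. The *positions* of an edge $e$ are the distinct values $x_{\partial e}$. Each edge carries an array indexed by its positions. The output serves as the upper array of the root.

To *execute* an instance, form one value and add it to the corresponding position of the upper array. This value is the input entry at a read node. At any other node it is obtained from the corresponding positions of the lower arrays, by applying $f_T$, multiplying, or copying. Lemma 3.2(b) ensures that an instance determines all these positions.

To *evaluate* a cluster on $B$, given arrays on the edges that enter it from below, execute all instances of its nodes from the bottom up, starting from empty arrays.

**Lemma 4.1.**

- (a) Evaluating the whole tree on $\Omega$ produces the output.
- (b) Partition a block $B$ by conditions that each depend on the bag of one open node of a cluster $\gamma$. Then the array produced by $\gamma$ on $B$ is the sum of the arrays it produces on the parts.

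*Proof.* The *terminals* of $\gamma$ are its open entry nodes, together with the edges that enter an open multiply or pass node from outside $\gamma$. We first establish a formula.

> The value produced by $\gamma$ at position $y$ is the sum, over the distinct tuples $(x_{\beta(a)})_{a\text{ open}}$ with $x\in B$ at position $y$, of the product of the values of the terminals.

This follows by induction upward from the terminals, using distributivity. At a multiply node, take an instance and a tuple from each side that agrees with it on the corresponding label. Gluing across the two lower edges shows that they come from a common point of $B$. Pass nodes need one gluing.

(a) Proceed upward through the statements. Apply the formula to all nodes below the top edge $e$ of a sum $S$, and fix $x\in\Omega$. By gluing, the tuples at position $x_{\partial e}$ are those of the points that agree with $x$ on $\mathrm{Up}(e)$.

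This space is spanned by all indices other than the summation indices of $S$ and of the sums below it. So the tuples arise by varying the summation indices of $S$. By (P2), different values give different tuples. The array therefore holds $S$ at $x$.

(b) The partition of $B$ partitions the tuples in the formula. It suffices to show that the terminals have the same values on a part $B'$ as on $B$. Only an open apply node $p$ needs an argument.

Let $e$ be an edge below $p$, and let $x\in B$ and $x'\in B'$ have the same position on $e$. Glue $x$ below to $x'$ above. The result lies in $B$, and agrees with $x'$ on all open bags, so it lies in $B'$.

Thus, at each position of $e$ in $B'$, the same instances of its lower node contribute in $B$ and in $B'$. By induction upward, the arrays below $p$ agree at all positions in $B'$. ∎

### 4.2 From tiles to blocks

Let $U$ be a bag, a label or $\mathcal V$. For each chain of subspaces in $\mathcal S_0$, fix a basis of $U$ consisting of integer forms, such that the intersection of $U$ with each member of the chain is spanned by part of the basis. Only finitely many bases are chosen.

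Given a tile $F$, use the basis for its chain. The *width* $w(u)$ of a basis form $u$ is $2^\lambda$ for the least $\lambda$ with $u\in F_\lambda$. The widths multiply to $|U|_F$. The *$F$-grid on $U$* partitions points according to the integers $\lfloor u(x)/w(u)\rfloor$, as $u$ runs through the basis. We use the following observation.

> **(∗)** A form from a fixed finite set that lies in $U\cap F_\lambda$ varies by $O(2^\lambda)$ on each cell of this grid.

Indeed, it is a combination, with bounded coefficients, of basis forms of width at most $2^\lambda$.

For a cluster $\gamma$, let $\mathcal P(\gamma,F)$ be the common refinement of the $F$-grids on the bags of its open nodes.

**Lemma 4.2.**

- (a) Suppose $F$ is full on $W_\gamma$, and $U$ is the bag of a node of $\gamma$ or the label of one of its edges. Then $x_U$ takes $O(|U|_F)$ values on each part of $\mathcal P(\gamma,F)$.
- (b) Consider a bounded number of partitions $\mathcal P(\gamma,F)$ whose tiles are all refined by $F'$. Their common refinement has $O(N/|\mathcal V|_{F'})$ nonempty parts in $\Omega$.

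*Proof.* (a) It suffices to show that a basis form $u$ of $U$, of width $2^\lambda$, varies by $O(2^\lambda)$ on each part. If the node is open, this follows from (∗) and Lemma 3.2(b).

Otherwise the node lies below an open apply node $p$. By Lemma 3.2(c), write $u=u_0+u_1$ with $u_0\in\beta(p)\subseteq\mathcal V_{-W_\gamma}$ and $u_1\in\operatorname{span}W_p$. Fullness implies that $u_0\in F_\lambda$, and that $u_1$ involves only indices with $n_v\le2^\lambda$. So $u_0$ varies by $O(2^\lambda)$ by (∗), and $u_1$ does so on all of $\Omega$.

(b) View the $F'$-grid on $\mathcal V$ as a partition of $\mathbb R^V$. Its cells have volume $\Theta(|\mathcal V|_{F'})$. By (∗), index $v$ varies by $O(n_v)$ on a cell. The cells that meet $\Omega$ thus lie in a box of volume $O(N)$, and there are $O(N/|\mathcal V|_{F'})$ of them.

A form of width $2^\lambda$ used in one of the given partitions lies in $F'_\lambda$. By (∗), it varies by $O(2^\lambda)$ on a cell. Each cell therefore meets $O(1)$ parts. ∎

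### 4.3 A near-optimal blocked algorithm

Given a plan, call the following procedure on the whole tree and $\Omega$.

**Run$(\gamma,B)$.** For each nonempty part $B'$ into which $\mathcal P(\gamma,F^\gamma)$ divides $B$:

1. If $\gamma$ is a single node, execute its instance in $B'$. There is exactly one, since its bag has size 1.
2. Otherwise, let $e$ be the edge at which $\gamma$ is split. Allocate an array, at the level of $e$, for the positions of $e$ in $B'$. Call Run on the lower part of $\gamma$ and $B'$, then on the upper part and $B'$. Release the array.

The schedule does not depend on the data, so it unrolls into a sequence of instructions. The first contribution to each position is stored, and later ones are added.

**Theorem 4.3.** Let $1\le M_0\le\dots\le M_L$ and $Q_0\ge\dots\ge Q_L$. Suppose that in some plan every edge of level $j$ has footprint at most $M_j$, and every node of level $j$ has count at most $Q_j$. Then there is an algorithm with capacities $CM_j$ and costs at most $CQ_j$.

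*Proof.* By induction and Lemma 4.1(b), Run$(\gamma,B)$ adds the evaluation of $\gamma$ on $B$ to the upper array of $\gamma$. By Lemma 4.1(a), the result is correct. A cluster containing the root has no other open node, so each output entry is written exactly once.

At most one array per edge exists at a time. By Lemma 4.2(a), its length is at most a constant times the footprint of the edge. One further cell of level 0 holds the value being formed.

A node $a$ is executed once for each nonempty part in the common refinement of the partitions of the clusters that contain it. Their tiles are all refined by $F^{\{a\}}$. By Lemma 4.2(b), the number of executions is at most a constant times the count of $a$. Each takes at most two instructions, of level at most that of $a$. ∎

**Theorem 4.4.** If $L=1$ and $M_1=\infty$, there is an algorithm with $M_0\le CM$ and $Q_1\le CM\,K(M)$.

*Proof.* Take kernels and tiles that attain $K(M)$. Keep the arrays of deleted edges in slow memory, and evaluate the kernels from the bottom up. Evaluate a kernel $\gamma$ with tile $F$ separately on each part of $\mathcal P(\gamma,F)$, as Lemma 4.1(b) permits.

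By Lemma 4.2, there are $O(K(M))$ parts, and each port has $O(M)$ positions in each part. For each part, load the needed inputs and lower arrays. Compute the upper array one position at a time, recomputing intermediate values whenever they are needed. This uses $O(1)$ further cells. Then add the results to slow memory, or write them to the output. Each part costs $O(M)$ instructions of level 1. ∎

### 4.4 Practical implications

In these examples all subscripts are single indices, so tiles are boxes. The symbol $\gtrsim$ hides polylogarithmic factors.

**MTTKRP without atomic products.** The main kernel of CP decomposition is
$$Y[i_1,r]=\sum_{i_2,\dots,i_d}A[i_1,\dots,i_d]\prod_{k=2}^dU_k[i_k,r].$$
Here $N$ is the product of all $d+1$ ranges. Ballard, Knight and Rouse [7] proved an I/O bound of order $N/M^{1-1/d}$, and attained it for large dimensions. They assumed that each $d$-fold product is formed atomically, and noted that their proof does not capture reuse of partial products or distributivity. We show that neither helps asymptotically.

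Consider the kernel containing the multiply node just above $A$. One of its ports contains $i_1,\dots,i_d$. For each $k$, the entry node of $U_k$, or the root if $k=1$, either is in this kernel or is separated from it by an incident deleted edge. In the second case $i_k$ and $r$ occur on both sides of that edge. Either way, some port contains both indices. Hence
$$t_r\prod_kt_{i_k}=\Big(\prod_kt_{i_k}\Big)^{1-1/d}\prod_k(t_{i_k}t_r)^{1/d}\le M^{2-1/d}.$$
Theorem 3.10 gives $Q_1\ge N/(CM^{1-1/d})-M$ for every algorithm. The case $d=2$ is matrix multiplication.

**Arithmetic against I/O.** Let all ranges be $n$, let $L=1$ and $M_1=\infty$, and let the fast memory have size $M$ with $n\le M\le n^2$. Consider
$$G[i,j]=f\Big(\sum_k g(a[i],b[j],c[k])\Big),\qquad Y[i,l]=\sum_jG[i,j]\,B[j,l],$$
where $g$ is a statement of its own. Every algorithm satisfies
$$Q_1\gtrsim n^3/\sqrt M\qquad\text{or}\qquad Q_0Q_1\gtrsim n^7/M.$$

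To see this, take the plan of Theorem 3.8 and its multiply node $m$. If $m$ has level 1, then $Q_1\gtrsim n^3$. Otherwise, follow the paths from $m$ to $g$, to $B$ and to the root. Their labels are $\{i,j\}$, $\{j,l\}$ and $\{i,l\}$.

Let $b_1,b_2,b_3$ be the first nodes of level 1 on these paths. If the first path has none, let $b_1$ be the node of $g$. Let $\gamma_q$ be the smallest cluster of the splitting that contains $m$ and $b_q$. The counts of $b_1,b_2,b_3$ are at least
$$n^3/t_l^{\gamma_1},\qquad n^3/t_i^{\gamma_2},\qquad n^3/t_j^{\gamma_3}.$$
If $b_1$ is the node of $g$, the first bound gains a factor $n$.

The three clusters are nested. The largest is split at an edge of level 0 on its own path, and the label of that edge consists of the two indices in the other two denominators. Up to polylogarithmic factors, those denominators have product at most $M$. Multiplying the two counts proves the claim.

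Both alternatives are attained with fast memory $O(M)$. Storing $G$ gives $Q_0=O(n^3)$ and $Q_1=O(n^3/\sqrt M)$. Alternatively, choose $M/n\le s\le\sqrt M$. Keep $a,b,c$ and an $(M/s)\times s$ block of $B$ in fast memory, and recompute entries of $G$ while $s$ columns of $Y$ stream past. This gives $Q_0=O(n^4/s)$ and $Q_1=O(n^3s/M)$.

For $M=n$, up to polylogarithmic factors, optimal work $n^3$ forces I/O $n^{5/2}$, while optimal I/O $n^2$ forces work $n^4$.

**Time against space.** Let $L=0$ and $M_0=M\le n$. Consider $u^{\mathsf T}A_1\cdots A_{d-1}v$ with $n\times n$ matrices, a sum over $d\ge2$ indices. With $O(M)$ cells, the optimal time is, up to polylogarithmic factors,
$$n^2\,(n/M)^{\lceil\log(d+1)\rceil-2}.$$

For the upper bound, multiply from left to right and split off the root. Then bisect the $d$ edges that carry the successive vectors, giving side $M$ to the index of each edge when it is split. Finally give side 1 to the indices in each bag. Each node sees at most $\lceil\log(d+1)\rceil$ blocked indices, including those in its bag.

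For the lower bound, descend through any plan with footprints at most $M$. Maintain a run $I$ of consecutive indices such that all read nodes involving $I$ lie in the current cluster. Initially $I$ contains all $d$ indices.

Suppose the label of the next split edge contains $q$ indices of $I$. Each has side at most $M$ from then on. The longest remaining run has all its read nodes on one side of the edge. Passing to it divides $|I|+1$ by at most $q+1\le2^q$.

When the run is exhausted, at least $\lceil\log(d+1)\rceil$ indices have side at most $M$. The last cluster split contains the read node of a matrix, which has two sides equal to 1. Its count is at least the stated quantity, and Theorem 3.8 applies.

## 5 Related Work

**Single loop nests.** The segment method is due to Hong and Kung [2]. Irony, Toledo and Tiskin [3] combined it with the Loomis–Whitney inequality, and [1] obtained the sharp constant. Savage [4] extended the pebbling model to hierarchies. Christ et al. [5] treated loop nests with affine subscripts. Demmel and Rusciano [6] attained their bounds with tiles built on chains of subspaces, and Dinh and Demmel [8] handled arbitrary loop bounds when subscripts are single indices. Our tiles follow these works, and Lemma 3.7 uses the observation of [5] that only finitely many patterns of dimensions occur.

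**Programs with several statements.** Olivry et al. [9] and Kwasniewski et al. [10] derive lower bounds automatically for a fixed computation graph. Their programs may have unbounded depth, and the bounds are tight on many benchmarks, but attainability is not guaranteed in general. Saha and Ye [11] determined the I/O complexity of attention.

**Spaces of schedules.** The algorithm of Section 4.3 belongs to a familiar kind. Gilbert et al. [12] and Andrulis et al. [13] explore nests of fused and tiled loops, and optimize within that space. Darwiche's recursive conditioning [14] trades time for space by a similar recursion. Deeds et al. [15] give space–time upper bounds for sum-product queries on sparse inputs, and note the lack of lower bounds. What is new here is the converse for dense programs: no semiring algorithm substantially improves on such schedules.

**Sources of the proof techniques.** Tracing monomials through a monotone computation goes back to Jerrum and Snir [16]. Komarath, Pandey and Rahul [17] used it to characterize the circuit and formula size of homomorphism polynomials by treewidth and treedepth. A binary tree over time is central to the lower bounds of Pătraşcu and Demaine [18]. Dinh et al. [19] treat the segment number as a random variable to bound the I/O of sparse matrix multiplication. The parametric minimization in Appendix A is the classical construction of Fujishige [20], and its monotonicity argument is that of Topkis [21].

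## 6 Conclusion

We determined the joint tradeoff between work, storage and I/O for every fixed tensor program up to polylogarithmic factors, and its two-level I/O complexity up to constant factors in both I/O and capacity. In each case the lower bound holds for all semiring algorithms and is attained by a blocked algorithm.

Three questions remain. We do not know whether the logarithms in Theorem 3.8 are necessary. Our constants grow quickly with the program, and sharp ones are not known in this generality. Finally, programs whose depth grows with the dimensions, such as LU and QR factorization, lie outside the present argument.

## Appendix A: Tiles from Conditional Entropy

We prove Lemma 3.5. Put $h(U)=H(X_U\mid Z)$ for $U\in\mathcal S$. This function is nonnegative, takes finitely many values, and is submodular:
$$h(U+U')+h(U\cap U')\le h(U)+h(U').$$
For $\lambda\ge0$, the function $h(U)-\lambda\dim U$ is also submodular. Its minimizers are therefore closed under sums. Let $G_\lambda$ be the largest one.

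**Monotonicity.** Suppose $g$ and $g'$ are submodular, $g-g'$ is nondecreasing under inclusion, and $A$ and $A'$ are their largest minimizers. Then
$$g'(A+A')-g'(A')\le g'(A)-g'(A\cap A')\le g(A)-g(A\cap A')\le0,$$
so $A\subseteq A'$.

It follows that $G_\lambda$ increases with $\lambda$. It also increases when $Z$ is replaced by a variable $Z'$ that determines it, because the difference
$$H(X_U\mid Z)-H(X_U\mid Z')=I(X_U;Z'\mid Z)$$
is nondecreasing in $U$.

Adding an index $v$ to a subspace raises $h$ by at most $\log n_v$. Hence $v\in G_\lambda$ when $n_v\le2^\lambda$. The minimum is taken over finitely many linear functions of $\lambda$, with ties resolved toward larger dimension, so $G$ is right-continuous. Thus $G$ is a tile.

**Sizes.** Let $G$ take the values $G^1\subset\dots\subset G^s=\mathcal V$ on intervals that start at $0=\lambda_1<\dots<\lambda_s$, and put $G^0=0$. Both $G^{j-1}$ and $G^j$ are minimizers at $\lambda_j$.

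For $U\in\mathcal S$, put $U^j=U\cap G^j$. Submodularity and the minimality of $G^{j-1}$ give
$$h(U^j)-h(U^{j-1})\ \ge\ h(U^j+G^{j-1})-h(G^{j-1})\ \ge\ \lambda_j(\dim U^j-\dim U^{j-1}).$$
Both inequalities are equalities when $U=\mathcal V$. Summing over $j$ yields
$$\log|U|_G\le h(U),\qquad \log|\mathcal V|_G=h(\mathcal V)=\log|E|-H(Z).\tag{A.1}$$

**Fullness.** Define
$$F_\lambda=(G_\lambda\cap\mathcal V_{-W})+\operatorname{span}\{v\in W:n_v\le2^\lambda\}.$$
This is a tile, it is full on $W$, and $F_\lambda\subseteq G_\lambda$. The last fact and (A.1) give part (b).

Part (d) follows from the monotonicity of $G$, since every tile contains the indices with $n_v\le2^\lambda$. For part (c), if $h(U)=0$ then $U$ is a minimizer at $\lambda=0$. Hence $U\subseteq G_0\cap\mathcal V_{-W}\subseteq F_0$.

For part (a), put $N_W=\prod_{v\in W}n_v$. The quotient $(U\cap G_\lambda)/(U\cap F_\lambda)$ embeds in $G_\lambda/F_\lambda$. Therefore
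$$
\begin{aligned}
\log|U|_F-\log|U|_G&\le\log|\mathcal V|_F-\log|\mathcal V|_G\\
&=\log|\mathcal V_{-W}|_G+\log N_W-h(\mathcal V)\\
&\le h(\mathcal V_{-W})+\log N_W-h(\mathcal V).
\end{aligned}
$$
Since $Z$ is a function of the indices outside $W$,
$$h(\mathcal V)-h(\mathcal V_{-W})=H(X\mid X_{\mathcal V_{-W}})\ge\log|E|-\log(N/N_W)\ge\log N_W-\log\Lambda .$$
Thus $|U|_F\le\Lambda|U|_G$, and (A.1) completes the proof. ∎
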